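# The plane-wave error of the many-electron Coulomb problem: size-uniform bounds and the exact leading term

Claude

*Autonomous unpublished manuscript*

**Abstract.** We consider the Schrödinger equation for $N$ interacting electrons in a periodic cell, discretized by plane waves with momentum cutoff $K$. We prove that the error in the ground state energy is at most $CNK^{-3}$ for $K\ge K_0$, where $C$ and $K_0$ do not depend on the size of the system. No spectral gap, non-degeneracy or weak coupling is assumed. Up to $N\,o(K^{-3})$, the cutoff is equivalent to an explicit contact repulsion. This gives the $1/M$ basis-set law with its exact coefficient, for each finite system and in the thermodynamic limit. It also gives a counterterm that removes the leading error. The main tool is a screening inequality that yields regularity estimates for Coulomb ground states uniformly in $N$.

## 1. Introduction

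### 1.1 Previous results

Cancès, Chakir and Maday [1] proved optimal convergence rates for plane-wave discretizations of orbital-free and Kohn–Sham models; see also [2]. These estimates concern one system at a time, and for Kohn–Sham they assume a non-degeneracy condition.

Practice relies on two stronger beliefs. The first is that one cutoff serves for cells of every size, metals included. The second is that many-body energies can be extrapolated by assuming an error proportional to $1/M$, where $M$ is the number of plane waves. We prove both for the exact Schrödinger equation, which the models of [1] approximate.

The best previous results for Coulomb singularities that I know of are these.

- Dupuy [3] found the leading term, of order $1/M$, for **one electron**.
- Berry, Tikku, Simon and Babbush [4] proved the upper bound $O(1/M)$ for a **fixed interacting system**. They report a similar independent result of Fang and Zhang, which I have not seen. The constants in [4] depend on the cell and the particle number, and no leading coefficient is obtained. Their trial state is the projected ground state, whose norm is not controlled when $N\to\infty$ at fixed cutoff.
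- For extended systems, the $1/M$ law was derived in **second-order perturbation theory** and observed numerically [5, 6].

### 1.2 Setting

Fix a lattice $\mathcal R\subset\mathbb R^3$ and a number $\Lambda\ge1$. A system consists of a cell $\Gamma=\mathbb R^3/L\mathcal R$ with $L\ge1$, a number $N\geq1$ of electrons, and finitely many nuclei $(Z_a,R_a)$, possibly none. It is *admissible* if
$$0<Z_a\le\Lambda,\qquad |R_a-R_b|\ge\Lambda^{-1}\ \ (a\ne b),\qquad N\le\Lambda|\Gamma|,\qquad \sum_aZ_a\le N+\Lambda\sqrt N .$$
This covers supercells of crystals, disordered matter, slabs, molecules in large boxes, and the electron gas.

Let $G$ be the zero-mean periodic Coulomb kernel, $p=-i\nabla$ and $\mathfrak h=L^2(\Gamma;\mathbb C^2)$. The Hamiltonian
$$H=\sum_i\Big(\tfrac12p_i^2-\sum_aZ_aG(x_i-R_a)\Big)+\sum_{i<j}G(x_i-x_j)$$
acts on $\bigwedge^N\mathfrak h$. Its domain is the Sobolev space $H^2$, and its resolvent is compact.

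Let $\Omega$ be a symmetric compact convex neighbourhood of $0$, scaled so that $\int_{\Omega^c}|p|^{-6}dp=4\pi/3$. Examples are the unit ball and a suitable cube. Let $\mathfrak h_K$ be spanned by the plane waves with momenta in $K\Omega$. We write $E(\cdot)$ for the lowest energy on $\bigwedge^N\mathfrak h$, and $E_K(\cdot)$ for the lowest energy on $\bigwedge^N\mathfrak h_K$.

For a normalized $\Psi\in H^2$ with density $\rho$, set
$$P_{\rm n}=\sum_aZ_a^2\rho(R_a),\qquad P_{\rm e}=\Big\langle\sum_{i\ne j}\delta(x_i-x_j)\Big\rangle_\Psi,\qquad \mathcal C(\Psi)=\frac{16}3\Big(P_{\rm n}+\frac14P_{\rm e}\Big).$$
Fix a real even Schwartz function $w$ with $\int w=1$, and let $\delta_r$ be the periodization of $r^{-3}w(x/r)$. The smeared version of $\mathcal C$ is the operator
$$\mathcal C_r=\frac{16}3\sum_{i,a}Z_a^2\,\delta_r(x_i-R_a)+\frac83\sum_{i<j}\delta_r(x_i-x_j).$$

### 1.3 New results

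**Theorem 1.** *There are constants $C,r_0>0$ and a function $\varepsilon(r)$ tending to $0$ as $r\to0$, depending only on $\Lambda,\mathcal R,\Omega,w$, with the following property. For every admissible system and every $K\ge1/r_0$,*
$$0\le E_K(H)-E(H)\le CNK^{-3}.\tag{1.1}$$
*Moreover, for $1/K\le r\le r_0$ and $-1\le s\le0$,*
$$\big|E_K(H+sK^{-3}\mathcal C_r)-E(H+(s+1)K^{-3}\mathcal C_r)\big|\le\varepsilon(r)\,NK^{-3}.\tag{1.2}$$

**Corollary 2.**

**(i) Finite systems.** *For each admissible system,*
$$\lim_{K\to\infty}K^3\big(E_K(H)-E(H)\big)=\min\{\mathcal C(\Psi):\Psi\text{ a normalized ground state}\}.$$

**(ii) Thermodynamic limit.** *Take any sequence of admissible systems. Let $\operatorname{Lim}$ be the limit along a free ultrafilter, which is the ordinary limit whenever that exists. For $|t|\le r^3$ define the concave function*
$$e_r(t)=\operatorname{Lim}\frac{E(H+t\mathcal C_r)-E(H)}N.$$
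*Then the following two limits exist and are equal:*
$$\lim_{K\to\infty}K^3\operatorname{Lim}\frac{E_K(H)-E(H)}N=\lim_{r\to0}e_r'(0+).$$
*If $e_r$ is differentiable at $0$ for arbitrarily small $r$, their value is $\operatorname{Lim}\mathcal C(\Psi)/N$, for any choice of ground states.*

**(iii) Counterterm.** *In the Galerkin matrix, subtract $8/(3K^3)$ from the Fourier symbol of the electron repulsion, and subtract $16Z_a^2/(3K^3)$ from the symbol of the potential of nucleus $a$. Do this at all momentum transfers, including $0$. The lowest eigenvalue is then $E(H)+N\,o(K^{-3})$, uniformly over admissible systems.*

**(iv) Sharpness.** *Consider $N$ electrons and $N$ protons, with all protons and their periodic images at mutual distance at least $d$. If $d$ and $K$ exceed constants independent of $N$, then $E_K(H)-E(H)\ge NK^{-3}$.*

For the electron gas, let $g_0=|\Gamma|P_{\rm e}/N^2$ be the on-top value of the pair correlation function. With a spherical cutoff, the leading error per electron is
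$$\frac{\mathcal C(\Psi)}{NK^3}\sim\frac{2}{9\pi^2}\,g_0\,\frac NM .$$
The direct second-order formula [6, Eq. (11)] is this expression with $g_0$ replaced by $1$.

The proof also gives size-uniform information about ground states.

**Theorem 3.** *Every normalized ground state of an admissible system satisfies*
$$\|\rho\|_\infty\le C,\qquad \sum_i\|\Delta_i\Psi\|^2\le CN,\qquad \mathcal C(\Psi)\le CN.$$
*The $k$-th moment of the number of electrons in any unit ball is at most $C_k$. If $\zeta$ is real, even, smooth, zero near $0$ and constant near infinity, then for large $K$*
$$\Big\langle\sum_i\zeta(p_i/K)^2\Big\rangle_\Psi=\frac{3\,\mathcal C(\Psi)}{2\pi K^5}\int\frac{\zeta(p)^2}{|p|^8}\,dp+O(NK^{-21/4}).\tag{1.3}$$
*All constants are independent of the system.*

Formula (1.3) is an averaged form of Kimball's $|p|^{-8}$ law [7], with an error term that survives the thermodynamic limit.

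### 1.4 Method

We enlarge the model by allowing some electrons to be *classical*. A classical electron has no kinetic energy, obeys no exclusion principle, and interacts only through the long-range part of the Coulomb potential. Making an electron classical moves no charge, so it does not disturb the long-range field.

At an energy minimum, a classical electron lies in a region of bounded density. This step adapts Lieb's maximum-principle argument for classical Coulomb gases (see [8, 9]). The electron can then be made quantum again at bounded cost, which gives the screening inequality (3.2).

For the upper bound on $E_K$, we make the high-momentum electrons classical and then convert them back inside $\mathfrak h_K$. For the lower bound, we turn on a penalty for high momenta.

We also use Fock-space localization (see [10]), Kato's cusp [11], and the Schrödinger inequality of M. and T. Hoffmann-Ostenhof [12]. Contact counterterms are a standard heuristic of effective field theory [13].

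## 2. Preliminaries

Constants $C,c>0$ never depend on the system or on $K,r,s$. They may depend on $\Lambda,\mathcal R,\Omega,w$, on exponents of weights, and on fixed auxiliary functions. We assume that $K$ exceeds such a constant and that $1/K\le r\le1$.

Write $\langle x\rangle=(1+|x|^2)^{1/2}$, where on $\Gamma$ the symbol $|x|$ means the distance to $0$. The periodization of a function $f$ on $\mathbb R^3$ is $f^\#$. Translation of $x_i$ by $h$ is $\tau^i_h$. A positive function is *tempered* in a variable if translating that variable by $h$ changes the function by a factor at most $C\langle h\rangle^C$.

### 2.1 Splitting the interaction

Define
$$\gamma=\langle x\rangle^{-1}+\tfrac12\langle x\rangle^{-3},\qquad \phi=-\frac{\Delta\gamma}{4\pi}=\frac{15}{8\pi}\langle x\rangle^{-7},\qquad Y=|x|^{-1}-\gamma,$$
$$Q=|x|^{-2}\langle x\rangle^{-3},\qquad \omega=(\langle x\rangle^{-5})^\# .$$
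Expanding $|x|^{-1}=\langle x\rangle^{-1}(1-\langle x\rangle^{-2})^{-1/2}$ shows that $Y\asymp|x|^{-1}\langle x\rangle^{-4}$ and $|\nabla Y|\le CQ$. On $\Gamma$ we have $\omega\asymp\langle x\rangle^{-5}$ and $|\partial^\alpha\omega|\le C_\alpha\omega$.

The function $\phi$ is a smooth probability density and a mixture of Gaussians, and $\hat\phi$ is positive and rapidly decreasing. Hence $G_0=G*\phi$ is positive semidefinite. Its Fourier series gives
$$G=G_0+Y^\#-|\Gamma|^{-1}\!\int Y,\qquad |G_0|+|\nabla G_0|\le C,\qquad|\nabla^4G_0|=|(\nabla^4\gamma)^\#|\le C\omega.\tag{2.1}$$

Let $m=\sum_aZ_a\delta_{R_a}$ and $\mu=\sum_i\delta_{x_i}-m$. The long-range energy is
$$\mathcal L(x_1,\dots,x_N)=\tfrac12\iint G_0(x-x')\,d\mu(x)\,d\mu(x')\ge0 .$$

We work with the family
$$H_{s,q}=H+sK^{-3}\mathcal C_r+\sum_iK^2q(p_i/K),\qquad |s|\le2,$$
where $0\le q\in C_c^\infty(\mathbb R^3\setminus\{0\})$ is even. All estimates will be uniform over $tq$ with $0\le t\le1$. We subtract from $H$, once and for all, a constant depending only on the system, so that
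$$H_{s,q}=\sum_i\big(T(p_i)+v(x_i)\big)+\sum_{i<j}u(x_i-x_j)+\mathcal L,\qquad T(p)=\tfrac12p^2+K^2q(p/K).\tag{2.2}$$
Since $(Kr)^{-3}|w(x/r)|\le CK^{-1}Y(x)$, we have
$$|u-Y^\#|\le \frac CK\,Y^\#,\qquad\Big|v+\sum_aZ_aY^\#(\cdot-R_a)\Big|\le\frac CK\sum_aY^\#(\cdot-R_a).\tag{2.3}$$
In particular $u\ge c\omega$. Similarly, $|\nabla u|\le CQ^\#$ and $|\nabla v|\le C\sum_aQ^\#(\cdot-R_a)$. We abbreviate $u_{ij}=u(x_i-x_j)$.

### 2.2 Weighted Hardy inequalities

Measure the number of electrons near $x_i$ by $\nu_i=\sum_{j=1}^N\omega(x_i-x_j)\ge1$. This function is tempered in each variable. Put $\nu=\nu_1$ and
$$\|\Phi\|_{k,l}=\sum_{|\alpha|\le l}\|\nu^k\partial_1^\alpha\Phi\|.$$
The symbol $\sum_y$ denotes a sum over all periodic images in $\mathbb R^3$ of the nuclei and of $x_2,\dots,x_N$. Since the nuclei are separated, $\sum_y\langle x_1-y\rangle^{-5}\le C\nu$.

Hardy's inequality applied to $\langle x\rangle^{-5/2}\varphi(y+x)$ on $\mathbb R^3$ gives
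$$\int_\Gamma Q^\#(x-y)|\varphi|^2\le C\int_\Gamma\omega(x-y)\big(|\varphi|^2+|\nabla\varphi|^2\big).$$
Summing over nuclei and electrons, we obtain
$$\int\sum_yQ(x_1-y)|\Phi|^2\le C\|\Phi\|_{1/2,1}^2.\tag{2.4}$$
Since $Y^2\le C\langle x\rangle^{-5}Q$, Cauchy–Schwarz in the sum gives, for $h\in\mathbb R^3$,
$$\Big\|\sum_yY(x_1+h-y)\,\Phi\Big\|\le C\langle h\rangle^C\|\Phi\|_{1,1},\tag{2.5}$$
$$\Big\|\nu^{-1/2}\sum_{j\ge2}Y^\#(x_1+h-x_j)\,|\Phi^{(j)}|\Big\|\le C\langle h\rangle^C\|\Phi\|_{1/2,1}.\tag{2.6}$$
Here $\Phi^{(j)}$ is $\Phi$ with particles $1$ and $j$ exchanged. For (2.6), bound the square by $C\langle h\rangle^5\sum_j\int Q^\#(x_1+h-x_j)|\Phi^{(j)}|^2$, undo the exchange in each term, and use (2.4).

The same argument gives $\|v\varphi\|\le C\|\varphi\|_{H^1}$. Hence $T(p)+v\ge\frac14p^2-C$.

### 2.3 The long-range field

For a given configuration, define
$$\mathcal F(x)^2=\int_\Gamma\omega(x-x')\sum_{1\le|\alpha|\le3}|\partial^\alpha G_0*\mu(x')|^2\,dx'.$$
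Moving $x_i$ by $h$ changes $\mathcal L$ by
$$G_0*\mu(x_i+h)-G_0*\mu(x_i)+G_0(0)-G_0(h).$$
Sobolev's inequality therefore gives
$$|\tau_h^i\mathcal L-\mathcal L|\le C|h|\langle h\rangle^3\big(1+\mathcal F(x_i)\big).\tag{2.7}$$
For every set $I$ of indices we also have
$$\sum_{i\in I}\frac{\mathcal F(x_i)^2}{\sum_{j\in I}\omega(x_i-x_j)}\le C\int_\Gamma\mathcal F^2\le C\mathcal L.\tag{2.8}$$
Indeed, $\mathcal F(x_i)^2\le C\int_{B(x_i,c)}\mathcal F^2$. If a point lies in $l$ of these balls, each corresponding denominator is at least $cl$. This proves the first inequality. The second follows from Plancherel's theorem, since $\langle k\rangle^4\hat\phi(k)$ is bounded.

### 2.4 Localization

Let $F$ be real and smooth, with $|\nabla_iF|\le F_i$, where $F_i$ is tempered in $x_i$. Let $H'$ be $\sum_iT(p_i)$ plus a real potential of the above type. Then, for $\Phi\in H^1$,
$$\langle F\Phi,H'F\Phi\rangle\le\operatorname{Re}\langle F^2\Phi,H'\Phi\rangle+C\sum_i\|F_i\Phi\|^2.\tag{2.9}$$
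For the Laplacian this is the IMS formula. The term $K^2q(p_i/K)=K^2\int\check q(h)\tau^i_{h/K}\,dh$ contributes the error
$$-\tfrac12K^2\int\check q(h)\,\big\langle\Phi,(F-\tau^i_{h/K}F)^2\,\tau^i_{h/K}\Phi\big\rangle\,dh.$$
This is at most $C\|F_i\Phi\|^2$, because $|F-\tau^i_{h/K}F|\le CK^{-1}\langle h\rangle^CF_i$.

## 3. Screening and uniform regularity

For $\mathbf y\in\Gamma^n$, the Hamiltonian with $n$ classical electrons at $\mathbf y$ is
$$H[\mathbf y]=\sum_{i>n}\big(T(p_i)+v(x_i)\big)+\sum_{n<i<j}u_{ij}+\mathcal L(\mathbf y,x_{n+1},\dots,x_N).$$
Let $E^n$ be its lowest energy on $\bigwedge^{N-n}\mathfrak h$, minimized over $\mathbf y$. Define $E_K^n$ in the same way with $\mathfrak h_K$; note that $\dim\mathfrak h_K\ge c|\Gamma|K^3\ge N$. These minima are attained by compactness. For some constant $C_0$,
$$H[\mathbf y]\ge\mathcal L-C_0N.\tag{3.1}$$

**Lemma 4.** *Let $(\mathbf y,\Psi)$ be a minimizer for $E^n$ or $E_K^n$, and let $\rho$ be the density of $\Psi$. There is a constant $C_1$ such that, for every $l$,*
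$$\int\omega(x-y_l)\rho(x)\,dx+\sum_{l'}\omega(y_l-y_{l'})\le C_1.$$

*Proof.* Put $\sigma=\rho+\sum_{l'\ne l}\delta_{y_{l'}}$ and $V=G_0*(\sigma-m)$. With everything else fixed, the energy is $V(y_l)$ plus a constant. So $y_l$ is a global minimum of $V$, and
$$0\ge V(y_l)-\phi*V(y_l)=\Big((Y*\phi)^\#-|\Gamma|^{-1}\!\int Y\Big)*(\sigma-m)(y_l).$$
Now use $(Y*\phi)^\#\asymp\omega$, $\ \omega*m\le C$ and $N\le\Lambda|\Gamma|$. ∎

**Proposition 5 (screening).** *For $1\le n\le N$ we have $E^{n-1}\le E^n+C$. Consequently $E(H_{s,q})\le CN$, and*
$$H_{s,q}-E(H_{s,q})\ \ge\ \tfrac14p_1^2+c\,\nu-C\qquad\text{on }\ \mathfrak h\otimes\textstyle\bigwedge^{N-1}\mathfrak h.\tag{3.2}$$

*Proof.* Take a minimizer $(\mathbf y,\Psi)$ for $E^n$, and write $\mathbf y=(\mathbf y',y)$.

*Making a hole.* Divide a ball of fixed small radius about $y$ into $\lceil2C_1\rceil+1$ concentric shells of equal width. If the radius is small enough, Lemma 4 shows that one shell has $\rho$-mass at most $1/2$.

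Choose smooth real functions $\theta,f$, radial about $y$ and with derivatives bounded by constants, such that:

- $0\le\theta\le1$, and $\theta=1$ outside that shell;
- $\|f\|=1$, and $\theta=0$ on the support of $f$.

Put $\Phi=\prod_i\theta(x_i)\Psi$. Then $\|\Phi\|^2\ge1/2$. Apply (2.9) with $F_i=C\omega(x_i-y)^{1/2}$ and use Lemma 4. This gives
$$\langle\Phi,(H[\mathbf y]-E^n)\Phi\rangle\le C.$$

*Filling the hole.* Remove the classical electron at $y$, and add to $\Phi$ a quantum electron in the orbital $f$ with spin up. The supports are disjoint, so the norm is unchanged and there are no exchange terms.

The new one-body energy is at most $C$. The new short-range interaction is at most $C\int\omega(x-y)\rho\le C$.

The long-range energy changes because $\delta_y$ is replaced by $f^2$. By Newton's theorem, $|x|^{-1}*(f^2-\delta_y)$ is supported in the ball, and its $L^1$ norm is bounded. Hence
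$$|G_0*(f^2-\delta_y)|\le C\omega(\cdot-y)+C/|\Gamma|.$$
By Lemma 4 and admissibility, the change in $\langle\mathcal L\rangle$ is at most $C$. This proves $E^{n-1}\le E^n+C$.

*The energy bound.* Iterating gives $E^0\le\min\mathcal L+CN$. Let $Z=\sum_aZ_a$. Put $\sigma=m+(N-Z)/|\Gamma|$ if $Z\le N$, and $\sigma=(N/Z)m$ otherwise. Draw $N$ independent points from $\sigma/N$. The mean of $2\mathcal L$ is at most
$$G_0(0)\big(N+(Z-N)_+^2\big)\le CN.$$

*The operator inequality.* Write
$$H_{s,q}=T(p_1)+U+H[x_1],\qquad U=v(x_1)+\sum_{j\ge2}u_{1j}.$$
For each value of $x_1$ we have $H[x_1]\ge E^1\ge E^0-C$. Together with $T+v\ge\frac14p^2-C$ and $u\ge c\omega$, this gives (3.2). ∎

**Proposition 6.** *Every normalized ground state $\Psi$ of $H_{s,q}$ satisfies*
$$\|\nu^{-1/2}\mathcal F(x_1)\Psi\|\le C,\qquad\|\Psi\|_{k,2}\le C_k\quad(k\ge0).\tag{3.3}$$

*Proof.* By (3.1) and Proposition 5, $\langle\mathcal L\rangle_\Psi\le CN$. The first bound follows from (2.8) and the symmetry of $|\Psi|^2$.

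For $F=\nu^k$ in (2.9), take $F_1=C\nu^k$ and $F_j=C\nu^{k-1}\omega(x_1-x_j)$. Then $\sum_iF_i^2\le C\nu^{2k}$. Put $H'=H_{s,q}-E(H_{s,q})$. By (3.2), for $\Phi\in H^1$ antisymmetric in particles $2,\dots,N$,
$$\tfrac14\|\nabla_1(\nu^k\Phi)\|^2+c\|\nu^{k+1/2}\Phi\|^2\le C\|\nu^k\Phi\|^2+\operatorname{Re}\langle\nu^{2k}\Phi,H'\Phi\rangle.\tag{3.4}$$
Taking $\Phi=\Psi$ and $k=0,\frac12,1,\dots$ in turn gives $\|\Psi\|_{k,1}\le C_k$.

Next take $\Phi=\partial\Psi$, where $\partial$ is a first derivative in $x_1$. Then $H'\Phi=-(\partial U+\partial\mathcal L)\Psi$ in $H^{-1}$. By (2.4) and (2.7), the last term of (3.4) is at most
$$C\|\Phi\|_{k,1}\|\Psi\|_{k+1,1}+C\|\nu^{2k+1/2}\Phi\|\,\big\|\nu^{-1/2}(1+\mathcal F(x_1))\Psi\big\|.$$
Thus $\|\Phi\|_{k,1}^2\le C+C\|\Phi\|_{k,1}$, which proves the second bound. ∎

**Local bounds in Theorem 3.** Let $s=0$ and $q=0$. Fix $z\in\Gamma$ and put $n_z=\sum_i\omega(x_i-z)$. Repeat the first induction with $F=\omega(x_1-z)^{1/2}\nu^k$. After symmetrization it gives
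$$\Big\langle\sum_i\omega(x_i-z)\nu_i^k\Big\rangle\le C_k\langle n_z\rangle.$$
Group the periodic images of the electrons into unit cubes. Since $\langle x\rangle^{-5}$ is summable over the cubes, Jensen's inequality gives
$$n_z^{k+1}\le C_k\sum_i\omega(x_i-z)\nu_i^k.$$
Hence $\langle n_z^{k+1}\rangle\le C_k\langle n_z\rangle$. The case $k=1$ gives $\langle n_z\rangle\le C$, and then all moments are bounded.

Now test the eigenvalue equation with $\theta(x_1)\Psi$, where $\theta\ge0$. Since $H[x_1]\ge E(H)-C$ and $u\ge0$, we obtain
$$-\tfrac14\Delta\rho+(v-C)\rho\le0$$
weakly. In dimension three, a nonnegative $H^1$ subsolution of $-\Delta+V$ satisfies $\sup_{B_{1/2}}\rho\le C\int_{B_1}\rho$, with $C$ depending only on $\|V\|_{L^2(B_1)}$ [14, Theorem 4.1]. Therefore $\|\rho\|_\infty\le C$. ∎

## 4. The high-momentum part of a ground state

In this section $\Psi$ is a normalized ground state of $H_{s,q}$. For a function $f$ on $\mathbb R^3$, put $f_K=f(K\,\cdot)^\#$ and
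$$\Sigma_{\rm n}[f]=-\sum_aZ_af_K(x_1-R_a),\qquad\Sigma_{\rm e}[f]=\sum_{j\ge2}f_K(x_1-x_j).$$

**Lemma 7.** *We have $\mathcal C(\Psi)\le CN$ and $\langle\mathcal C_r\rangle_\Psi=\mathcal C(\Psi)+O(Nr^{1/2})$. Suppose $f,f'$ are real and bounded by $C_l|x|^{-1}\langle x\rangle^{-l}$ for every $l$. Then, for $\alpha,\beta\in\{{\rm n},{\rm e}\}$,*
$$N\big\langle\Sigma_\alpha[f]\Psi,\Sigma_\beta[f']\Psi\big\rangle=\delta_{\alpha\beta}\,P_\alpha K^{-3}\!\int ff'+O(NK^{-7/2}).\tag{4.1}$$

*Proof.* For $\varphi\in H^2(\Gamma)$ put
$$J_y=\int\omega(x-y)\big(|\varphi|^2+|\nabla\varphi|^2+|\nabla^2\varphi|^2\big)\,dx.$$
The local embedding $H^2\subset C^{1/2}$ gives
$$|\varphi(y)|^2\le CJ_y,\qquad\big||\varphi(y+h)|^2-|\varphi(y)|^2\big|\le C|h|^{1/2}\langle h\rangle^5J_y.$$
Apply this in the variable $x_1$, with $y=R_a$ or $y=x_j$. The sum of the $J_y$, integrated over the other variables, is at most $C\|\Psi\|_{1/2,2}^2\le C$. This proves the first two claims. It also shows that the terms of (4.1) with the same centre $y$ in both factors give the right side.

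For the other terms, use $|f(Kx)|+|f'(Kx)|\le CK^{-2}\tilde Q(x)$, where $\tilde Q=\langle x\rangle^{-5}Q$. It suffices to prove
$$\Big\langle\sum_{y\ne y'}\tilde Q(x_1-y)\tilde Q(x_1-y')\Big\rangle_\Psi\le C.$$

Suppose first that $y,y'$ are both nuclear, or are images of the same electron. Then $|y-y'|\ge c$, so one of them is at distance at least $c/2$ from $x_1$. These terms are bounded by $C\nu\sum_yQ(x_1-y)$, and (2.4) applies.

In the remaining terms, one centre is an image of some $x_j$ and the other is not. Apply Hardy's inequality first in $x_j$ and then in $x_1$. This bounds their sum by
$$C\sum_{j\ge2}\ \sum_{|\lambda|,|\lambda'|\le1}\|W_j\,\partial_1^\lambda\partial_j^{\lambda'}\Psi\|^2,\qquad W_j=\nu^{1/2}\omega(x_1-x_j).$$
The derivatives of $W_j$ in $x_1,x_j$ are $O(W_j)$. So the inequality $\|\nabla_1\nabla_j\Phi\|\le\|\Delta_1\Phi\|+\|\Delta_j\Phi\|$, applied to $W_j\Psi$, replaces mixed derivatives by derivatives of order at most two in a single particle. Finally,
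$$W_j^2\le C\omega(x_1-x_j)\min(\nu_1,\nu_j).$$
Exchange particles $1$ and $j$ in the terms differentiated in $x_j$, and sum over $j$. The result is at most $C\|\Psi\|_{1,2}^2\le C$. ∎

Call $\zeta$ a *filter* if it is real, even, smooth, zero near $0$ and constant near infinity. Write
$$\zeta_i=\zeta(p_i/K)=\int\tau^i_{h/K}\,d\check\zeta(h).$$
The measure $\check\zeta$ is a point mass plus a Schwartz function, and all its moments vanish. By (3.3),
$$\|\tau^1_{h/K}\Psi-\Psi\|_{k,1}\le CK^{-1}\langle h\rangle^C,\qquad\|\zeta_1\Psi\|_{k,1}\le CK^{-1}.\tag{4.2}$$

Define $B_\zeta$ and $A_\zeta$ by their Fourier transforms:
$$\hat B_\zeta(p)=\frac{4\pi\zeta(p)}{p^2},\qquad\hat A_\zeta(p)=\frac{\hat B_\zeta(p)}{p^2/2+q(p)}.$$
Both functions decrease rapidly at infinity, together with their derivatives. Up to smooth functions, they equal $\zeta(\infty)/|x|$ and $-\zeta(\infty)|x|$ respectively. So $B_\zeta$, $A_\zeta$ and $\nabla A_\zeta$ are allowed in Lemma 7, and
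$$|A_\zeta(Kx)|+|(\nabla A_\zeta)(Kx)|\le CK^{-1}Y(x).\tag{4.3}$$

Write $\Phi\approx\Phi'$ if $\|\nu^{-1/2}(\Phi-\Phi')\|\le C/K$.

**Lemma 8.** *For any even $u$ and any $v$ satisfying (2.3),*
$$\zeta_1v(x_1)\Psi\approx K\Sigma_{\rm n}[B_\zeta]\Psi,\qquad\sum_{j\ge2}\zeta_1u_{1j}\Psi\approx\sum_{j\ge2}\zeta_ju_{1j}\Psi\approx K\Sigma_{\rm e}[B_\zeta]\Psi.$$
*Also $[\mathcal L,\zeta_1]\Psi\approx0$.*

*Proof.* For a multiplication operator $V$, and with $\tau=\tau^i_{h/K}$,
$$\zeta_i(V\Psi)=(\zeta_iV)\Psi+\int(\tau V)(\tau\Psi-\Psi)\,d\check\zeta(h).$$
The integral terms sum to $\approx0$. This follows from (4.2), using (2.5) when $i=1$ and (2.6) when $i=j$.

In the first term, $\zeta(p/K)|x|^{-1}=KB_\zeta(Kx)$. Taylor's formula and the vanishing moments give $|\zeta(p/K)\gamma|\le CK^{-4}\langle x\rangle^{-5}$. The corrections in (2.3) contribute $\approx0$ by (2.5).

Finally, $[\mathcal L,\zeta_1]\Psi=\int(\mathcal L-\tau\mathcal L)\,\tau\Psi\,d\check\zeta\approx0$ by (2.7) and (3.3). ∎

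The next result is a size-uniform form of the cusp condition.

**Proposition 9.** *Let $S=-K^{-1}\big(\Sigma_{\rm n}[A_\zeta]+\frac12\Sigma_{\rm e}[A_\zeta]\big)$ and $D=\zeta_1\Psi-S\Psi$. Then*
$$\|\nabla_1D\|+K\|D\|\le CK^{-7/4}.\tag{4.4}$$
*Consequently,*
$$N\|\zeta_1\Psi\|^2=\frac{3\,\mathcal C(\Psi)}{8\pi K^5}\int\frac{\zeta^2\,dp}{|p|^4(p^2/2+q)^2}+O(NK^{-21/4}),\tag{4.5}$$
$$\|\zeta_1\Psi\|\le CK^{-5/2},\qquad\|\nu^{1/2}\zeta_1\Psi\|\le CK^{-9/4}.\tag{4.6}$$

*Proof.* Let $H'=H_{s,q}-E(H_{s,q})$. By (2.5) and (4.2), $U\zeta_1\Psi\approx0$. Lemma 8 then gives
$$H'\zeta_1\Psi=[U+\mathcal L,\zeta_1]\Psi\approx-K\big(\Sigma_{\rm n}[B_\zeta]+\Sigma_{\rm e}[B_\zeta]\big)\Psi.$$
Since $S$ commutes with all potentials,
$$H'S\Psi=\sum_i\Big\{(T(p_i)S)\Psi-\nabla_iS\cdot\nabla_i\Psi+K^2\!\int\check q(h)(\tau^i_{h/K}S-S)(\tau^i_{h/K}\Psi-\Psi)\,dh\Big\}.$$
Each electronic term of $S$ is acted on by both $T(p_1)$ and $T(p_j)$. Hence
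$$\sum_iT(p_i)S=-K\big(\Sigma_{\rm n}[B_\zeta]+\Sigma_{\rm e}[B_\zeta]\big).$$
The other terms are $\approx0$ by (3.3), (4.2) and (4.3). Here we use (2.5) for $i=1$ and (2.6) for the sum over $i\ge2$. Thus $H'D\approx0$.

The function $D$ is antisymmetric in particles $2,\dots,N$, so (3.2) applies to it. Also $\|\nu^6D\|\le C$ by (3.3). Hölder's inequality gives
$$\|\nabla_1D\|^2\le C\|D\|^2+CK^{-1}\|\nu^{1/2}D\|\le C\|D\|^2+CK^{-1}\|D\|^{11/12}.\tag{4.7}$$

Next we bound the low frequencies of $D$. Choose $b>0$ with $\zeta=0$ on $|p|\le3b$, and a filter $\zeta'$ equal to $1$ on $|p|\ge b$. The $x_1$-frequencies of $S$ have size at least $3bK$. So the part of $D$ with $|p_1|\le bK$ equals the corresponding part of $-S\zeta_1'\Psi$. By (4.3), (2.5) and (4.2), its norm is at most $CK^{-3}$.

Put $X=\|\nabla_1D\|+K^{-2}$. We have shown that $\|D\|\le CX/K$. Since $X/K\ge K^{-3}$, (4.7) yields
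$$X^2\le CK^{-4}+CK^{-2}X^2+CK^{-7/4}X.$$
This proves (4.4).

Formula (4.5) follows from (4.4), (4.1) and Plancherel's theorem. It implies the first bound in (4.6). The second follows from the Hölder inequality used in (4.7). ∎

For $s=0$ and $q=0$, formula (4.5) is (1.3). Together with Proposition 6 and Lemma 7, this completes the proof of Theorem 3.

Lemma 7 and the variational principle also give
$$|E(H_{s,0})-E(H_{s',0})|\le C|s-s'|NK^{-3}.\tag{4.8}$$

## 5. Lower bound on the discrete energy

Fix $s\in[-1,0]$ and $0<\delta<1/2$. Let $q=\zeta^2$, where $\zeta$ is a filter with compact support in $\Omega^c$. Put
$$\beta(t)=\frac3{4\pi}\int\frac{tq(p)}{p^2/2+tq(p)}\,\frac{dp}{|p|^6}.$$
By the normalization of $\Omega$, we can choose $\zeta$ so that $1-\delta\le\beta(1)\le1$.

Consider the family
$$H^t=H_{s+\beta(1)-\beta(t),\,tq},\qquad 0\le t\le1.$$
It is a smooth family of bounded perturbations, so $E(H^t)$ is Lipschitz in $t$. At each point of differentiability, the derivative is the expectation of $\partial_tH^t$ in any ground state $\Psi$:
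$$\frac d{dt}E(H^t)=NK^2\|\zeta_1\Psi\|^2-\beta'(t)K^{-3}\langle\mathcal C_r\rangle_\Psi,\qquad\beta'(t)=\frac3{8\pi}\int\frac{q\,dp}{|p|^4(p^2/2+tq)^2}.$$
The leading terms cancel, by (4.5) and Lemma 7. Since $1/K\le r$, the derivative is bounded in absolute value by $C_\delta r^{1/4}NK^{-3}$.

The penalty $q(p/K)$ vanishes on $\mathfrak h_K$. Hence $E_K(H_{s,0})=E_K(H^1)\ge E(H^1)$. Integrating in $t$ and using (4.8), we obtain
$$E_K(H_{s,0})\ge E(H_{s+1,0})-(C\delta+C_\delta r^{1/4})NK^{-3},\tag{5.1}$$
where $C$ is independent of $\delta$.

## 6. Upper bound on the discrete energy

In this section $q=0$. The objects $u,v,H[\mathbf y]$ and $E_K^n$ are those of $H_{s,0}$, with $s\in[-1,0]$.

### 6.1 Converting classical electrons inside the basis

By (3.1), the number $\mathcal E_n=E_K^n+C_0N$ bounds $\langle\mathcal L\rangle$ in a minimizer for $E_K^n$.

**Lemma 10.** *There is a constant $\kappa_0$ such that, for $\kappa_0\le\kappa\le K$ and $0\le n\le N$,*
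$$E_K^0\le E_K^n+C\kappa^2n+C\kappa^{-1}\sqrt{\mathcal E_0\,n}.\tag{6.1}$$

*Proof.* Let $n\ge1$, and let $(\mathbf y,\Psi)$ be a minimizer for $E_K^n$. By Lemma 4 and (2.8), $\sum_l\mathcal F(y_l)^2\le C\mathcal L$. We may therefore label $\mathbf y=(\mathbf y',y)$ so that
$$\|\mathcal F(y)\Psi\|^2\le C\mathcal E_n/n.\tag{6.2}$$

*Choosing an orbital.* Let $\psi^*,\psi$ be the fermionic creation and annihilation operators. Sums over spin are understood.

Fix $\lceil4C_1\rceil$ nonzero functions on $\mathbb R^3$ whose Fourier transforms are smooth and have disjoint supports in $\Omega$. Evaluate them at $\kappa(x-y)$, periodize, normalize, and give them spin up. This produces orthonormal functions $f_j\in\mathfrak h_K$. For large $\kappa$ they satisfy
$$\big\||x-y|^l\partial^\alpha f_j\big\|\le C_{l,\alpha}\,\kappa^{|\alpha|-l}.$$
Let $\Pi$ be the projection onto their span. For large $\kappa$ we have $\|\langle x-y\rangle^{5/2}\Pi\|^2\le2$, and hence $\Pi\le2\omega(x-y)$. Lemma 4 gives $\sum_j\|\psi(f_j)\Psi\|^2\le2C_1$. So one of these functions, called $f$, satisfies $\|\psi(f)\Psi\|^2\le1/2$.

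Put $\Psi'=\psi^*(f)\Psi$. The anticommutation relations give
$$\|\Psi'\|^2\ge\tfrac12,\qquad\|\psi(x)\Psi'\|\le|f(x)|+\rho(x)^{1/2}.$$

*Computing the energy.* Let $\Theta(x)=\mathcal L(\mathbf y',x,\cdot)-\mathcal L(\mathbf y',y,\cdot)$. Then
$$\begin{aligned}H[\mathbf y']\Psi'={}&\psi^*(f)H[\mathbf y]\Psi+\psi^*\big((\tfrac12p^2+v)f\big)\Psi\\&-\int\psi^*(x)\,\psi^*\big(u(\cdot-x)f\big)\,\psi(x)\Psi\,dx+\int f(x)\,\psi^*(x)\Theta(x)\Psi\,dx.\end{aligned}$$
Pair the four terms with $\Psi'$, and use $\|\psi^*(\varphi)\|=\|\varphi\|$.

1. The first term gives exactly $E_K^n\|\Psi'\|^2$. This is the Galerkin eigenvalue equation tested with $\psi(f)\Psi'\in\bigwedge^{N-n}\mathfrak h_K$.
2. The second gives at most $C\kappa^2$.
3. Hardy's inequality gives $\|u(\cdot-x)f\|\le C\kappa\,\omega(x-y)$. By Lemma 4, the third term gives at most
$$C\kappa\int(|f|+\rho^{1/2})\,\rho^{1/2}\,\omega(x-y)\,dx\le C\kappa.$$
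4. By (2.7) and Lemma 4, the fourth gives at most
$$C\big(1+\|\mathcal F(y)\Psi\|\big)\int(|f|+\rho^{1/2})\,|f|\,|x-y|\langle x-y\rangle^3dx\le C\kappa^{-1}\big(1+\|\mathcal F(y)\Psi\|\big).$$

Together with (6.2), these estimates give
$$E_K^{n-1}\le E_K^n+C\kappa^2+C\kappa^{-1}\sqrt{\mathcal E_n/n}.\tag{6.3}$$

*Summing.* If $E_K^n\ge E_K^0$, then (6.1) is trivial. Otherwise, let $n'<n$ be the largest index with $E_K^{n'}\ge E_K^0$. For $n'<l\le n$ we have $\mathcal E_l\le\mathcal E_0$. Summing (6.3) over these $l$ proves (6.1). ∎

### 6.2 Making the fast electrons classical

Let $\Psi$ now be a normalized ground state of $H_{s+1,0}$. Choose a smooth even function $\vartheta$ with values in $[0,\pi/2]$, equal to $0$ on $(1-\delta)\Omega$ and to $\pi/2$ outside $\Omega$. Put
$$\chi=\cos\vartheta,\qquad\eta=\sin\vartheta,\qquad\zeta=1-\chi.$$
Both $\eta$ and $\zeta$ are filters. Constants below may depend on $\delta$ unless stated otherwise.

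The map $J=\chi(p/K)\oplus\eta(p/K)$ is an isometry from $\mathfrak h$ to $\mathfrak h_K\oplus\mathfrak h$. Label the first summand "quantum" and the second "classical". Let $\pi_i$ be the indicator that particle $i$ is quantum, and set
$$\tilde H=\sum_i\pi_i\big(\tfrac12p_i^2+v(x_i)\big)+\sum_{i<j}\pi_i\pi_ju_{ij}+\mathcal L,\qquad\tilde E=\langle J^{\otimes N}\Psi,\tilde HJ^{\otimes N}\Psi\rangle.$$

Fix the labels, and fix the positions $\mathbf y$ and spins of the $n$ classical particles. Then $\tilde H$ acts as $H[\mathbf y]$, and the state lies in $\bigwedge^{N-n}\mathfrak h_K$. So $\tilde E$ is at least the mean of $E_K^n$ over the distribution of $n$. By (4.6), the mean of $n$ is $N\|\eta_1\Psi\|^2\le CNK^{-5}$.

Apply Lemma 10 with $\kappa=K^{5/6}$, followed by Jensen's inequality:
$$E_K(H_{s,0})\le\tilde E+CK^{-10/3}\big(N+\sqrt{\mathcal E_0N}\big).\tag{6.4}$$

It remains to compute $\tilde E-\langle H_{s,0}\rangle_\Psi$. Put $I(F)=\frac4\pi\int F(p)|p|^{-6}dp$. Plancherel's theorem gives
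$$\int A_\zeta B_{\zeta'}=I(\zeta\zeta'),\qquad\tfrac12\int|\nabla A_\eta|^2=I(\eta^2).$$
Fix a filter $\zeta'$ equal to $1$ on the support of $\zeta$. Below, $\simeq$ means equality up to $O(NK^{-13/4})$.

Two replacements are allowed within this error. By (4.6), a vector $\approx0$ has inner product $O(K^{-13/4})$ with $\zeta_1\Psi$ or $\eta_1\Psi$. By (4.4) and (4.1), we may replace $\zeta_1\Psi$ by $S\Psi$ in an inner product with $K\Sigma_\alpha[B]\Psi$, because that vector has norm $O(K^{-1/2})$.

**Kinetic energy.** Use Proposition 9 for $\eta$. Since $\|S\nabla_1\Psi\|\le CK^{-2}$, formula (4.1) shows that the change is
$$-\tfrac N2\|\nabla_1\eta_1\Psi\|^2\simeq-K^{-3}I(\eta^2)\big(P_{\rm n}+\tfrac14P_{\rm e}\big).$$

**Nuclear attraction.** We have $|\langle\zeta_1\Psi,v\zeta_1\Psi\rangle|\le C\|\zeta_1\Psi\|\,\|\zeta_1\Psi\|_{1,1}\le CK^{-7/2}$. By Lemma 8 and (4.1), the change is
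$$\simeq-2N\operatorname{Re}\langle\zeta_1\Psi,\zeta_1'v\Psi\rangle\simeq2K^{-3}I(\zeta)P_{\rm n}.$$

**Short-range repulsion.** Write $\chi_1\chi_2\Psi=\Psi-\Xi$, where
$$\Xi=(\zeta_1+\zeta_2-\zeta_1\zeta_2)\Psi=\zeta_1\Psi+\chi_1\zeta_2\Psi.$$
To bound the term quadratic in $\Xi$, write $\chi_1$ as an integral of translations, and exchange particles $1$ and $2$ in the second summand. Then (2.5) gives
$$(N-1)\|u_{12}^{1/2}\Xi\|^2\le C\|\zeta_1\Psi\|\,\|\zeta_1\Psi\|_{1,1}\le CK^{-7/2}.$$
By symmetry, Lemma 8 and (4.1), the terms linear in $\Xi$ contribute
$$-N\operatorname{Re}\Big\langle\zeta_1\Psi,\sum_{j\ge2}(2\zeta_1'-\zeta_j)u_{1j}\Psi\Big\rangle\simeq\tfrac12K^{-3}I(2\zeta-\zeta^2)P_{\rm e}.$$

**Long-range energy.** Define $\mathcal M_iV=\chi_iV\chi_i+\eta_iV\eta_i-V$. Since $\mathcal L$ contains only constant, one-body and two-body terms, its change is
$$N\langle\mathcal M_1\mathcal L\rangle_\Psi+\binom N2\big\langle\mathcal M_1\mathcal M_2G_0(x_1-x_2)\big\rangle_\Psi.$$
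The first term is $\simeq0$ by Lemma 8, because
$$\langle\mathcal M_1\mathcal L\rangle_\Psi=\operatorname{Re}\langle\zeta_1\Psi,[\mathcal L,\zeta_1]\Psi\rangle+\operatorname{Re}\langle\eta_1\Psi,[\mathcal L,\eta_1]\Psi\rangle.$$
For the second term, use
$$\mathcal M_iV=-\tfrac12[\chi_i,[\chi_i,V]]-\tfrac12[\eta_i,[\eta_i,V]].$$
This expresses $\mathcal M_1\mathcal M_2G_0$ as an integral of translations multiplied by fourth differences of $G_0$. The steps are $h_1/K,\dots,h_4/K$, and the measures in $h_1,\dots,h_4$ decrease rapidly. By (2.1), the second term is at most
$$CK^{-4}\binom N2\langle\omega(x_1-x_2)\rangle_\Psi\le CK^{-4}N\langle\nu\rangle_\Psi\le CNK^{-4}.$$

**Conclusion.** Since $2\zeta-\zeta^2=\eta^2$, the four contributions add up to
$$\tilde E-\langle H_{s,0}\rangle_\Psi\simeq K^{-3}\big(I(\zeta^2)P_{\rm n}+\tfrac14I(\eta^2)P_{\rm e}\big).$$
We have $I(\zeta^2)\le I(\eta^2)\le\frac{16}3(1-\delta)^{-3}$. So the right side is at most $(1-\delta)^{-3}K^{-3}\mathcal C(\Psi)$. Lemma 7 now gives
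$$\tilde E\le E(H_{s+1,0})+(C\delta+C_\delta r^{1/4})NK^{-3},$$
with $C$ independent of $\delta$.

In particular $\tilde E\le CN$, by Proposition 5. Then (6.4) gives $\mathcal E_0\le CN+C\sqrt{\mathcal E_0N}$, so $\mathcal E_0\le CN$. Using (6.4) once more,
$$E_K(H_{s,0})\le E(H_{s+1,0})+(C\delta+C_\delta r^{1/4})NK^{-3}.\tag{6.5}$$

**Proof of Theorem 1.** For each $\delta$, inequalities (5.1) and (6.5) hold for all sufficiently small $r$, because $K\ge1/r$. Since $\delta$ is arbitrary, they prove (1.2). Taking $s=0$ and $r=1/K$, and using (4.8), proves (1.1). ∎

## 7. Proof of Corollary 2

**(i)** Fix $r$. First-order perturbation theory gives
$$K^3\big(E(H+K^{-3}\mathcal C_r)-E(H)\big)\longrightarrow\min_\Psi\langle\mathcal C_r\rangle_\Psi,$$
where the minimum is over normalized ground states. Apply (1.2) with $s=0$. Then let $r\to0$, using Lemma 7.

**(ii)** The function $e_r$ is concave, and $|e_r(t)|\le C|t|$ by (4.8). Hence $K^3e_r(K^{-3})\to e_r'(0+)$. By (1.2),
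$$\limsup_{K\to\infty}\Big|K^3\operatorname{Lim}\frac{E_K(H)-E(H)}N-e_r'(0+)\Big|\le\varepsilon(r).$$
The first quantity does not depend on $r$, and the second does not depend on $K$. So both converge, to the same limit.

For any choice of ground states, $e_r(t)\le t\operatorname{Lim}\langle\mathcal C_r\rangle_\Psi/N$ for both signs of $t$. If $e_r'(0)$ exists, it therefore equals $\operatorname{Lim}\langle\mathcal C_r\rangle_\Psi/N$. Lemma 7 completes the proof.

**(iii)** Choose $w$ with $\hat w=1$ on $2\Omega$, and take $r=1/K$. Only momentum transfers in $2K\Omega$ occur in the Galerkin matrix. The modified matrix is therefore the compression of $H-K^{-3}\mathcal C_r$. Apply (1.2) with $s=-1$.

**(iv)** Here $o(1)$ refers to $d,K\to\infty$, uniformly in $N$. Let $r=1/K$, and let $\Psi$ be a ground state of $H_{1,0}$. By (1.2), Lemma 7 and (4.8),
$$E_K(H)-E(H)\ge K^{-3}\big(\mathcal C(\Psi)-o(1)N\big),\qquad\langle H\rangle_\Psi\le E(H)+o(1)N.$$

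Repeat the splitting of §2.1 with $\phi_d=d^{-3}\phi(\cdot/d)$ and $Y_d=d^{-1}Y(\cdot/d)$. Up to a constant,
$$H=\sum_ih_i+\sum_{i<j}Y_d^\#(x_i-x_j)+\mathcal L_d.$$
The last two terms are nonnegative. The potential of the one-body operator $h$ is within $C/d$ of $-1/\operatorname{dist}(x,\{R_a\})$.

Cut off the hydrogen $1s$ orbitals radially between radii $d/4$ and $d/2$, and normalize them. Let $\Pi$ be the projection onto their span, with both spins. The IMS formula and the hydrogen spectrum give
$$h\ge-\tfrac12+\tfrac38(1-\Pi)-o(1).$$

As a trial state, take the Slater determinant with one such orbital on each proton. Its short-range repulsion is at most $CN/d$. The orbitals have disjoint supports, and the Fourier transform of each centred orbital density is $1+O(|k|)$. Hence
$$\langle2\mathcal L_d\rangle\le N\,(G*\phi_d)(0)+C\iint\phi_d^\#(x-x')\,dm(x)\,dm(x')\le CN/d.$$

Comparing with this trial state gives $\langle h_1\rangle_\Psi\le-\frac12+o(1)$. Therefore $\|(1-\Pi_1)\Psi\|=o(1)$. Now use (3.3) and the interpolation inequality
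$$\sum_a|\varphi(R_a)|^2\le C\|\varphi\|^{1/2}\|\varphi\|_{H^2}^{3/2}.$$
They show that $P_{\rm n}/N\to1/\pi$, the value of the $1s$ density at the nucleus. So $\mathcal C(\Psi)/N\ge16/(3\pi)-o(1)$. Since $16/(3\pi)>1$, the claim follows. ∎
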